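\documentclass{amsproc}
\usepackage[T1]{fontenc}
\usepackage{amssymb,mathtools}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\covol}{covol}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\M}{M}

\newtheorem{theoremA}{Theorem}
\renewcommand{\thetheoremA}{\Alph{theoremA}}
\swapnumbers
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{proposition}[subsection]{Proposition}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{problem}[subsection]{Problem}
\theoremstyle{definition}
\newtheorem{remark}[subsection]{Remark}

\title{Waring's Problem for Small Subgroups of Prime Fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

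\begin{document}

\begin{abstract}
We prove that Konyagin's bound $(\log k)^{2+\eps}$ in Waring's problem for $k$-th powers modulo a prime can be replaced, in its whole range of validity, by $(\log k)^{1+\eps}$. The exponent $1$ is optimal. We also prove that the Markov chain $x\mapsto ax+b$ on $\F_p$ mixes in time $(\log p)^{1+o(1)}$, for every prime $p$ and every $a$ of order at least $\log p$. Finally, we study expansions of length $O(\log p)$ in a given base. For one base these are obstructed by Lehmer's problem; we show that for almost all primes the obstruction disappears when two independent bases are available.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and main results}

Let $p$ be an odd prime, $k<p-1$ a divisor of $p-1$, and $H\subset\F_p^\times$ the group of non-zero $k$-th powers. Its order is $t=(p-1)/k\geq2$. \emph{Waring's number} $\gamma(k,p)$ is the least $s$ such that every element of $\F_p$ is a sum of at most $s$ elements of $H$. If the summands may carry signs, the least such $s$ is denoted by $\delta(k,p)$. The two numbers agree when $t$ is even. Counting sums gives
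\begin{equation}\label{eq:lower}
\gamma(k,p)\geq\delta(k,p)\geq\frac{\log p}{\log(2t+1)}.
\end{equation}

We are concerned with upper bounds when $H$ is small. Heilbronn \cite{He} conjectured that $\gamma(k,p)\ll k^{1/2}$ for $t>2$, and that $\gamma(k,p)\ll_\eps k^\eps$ for $t>t_0(\eps)$. The first statement was proved by Cipra, Cochrane and Pinner \cite{CCP}. The second is due to Konyagin, who also found that the bound becomes polylogarithmic once $t$ is about $\log k$ (see also \cite{KS}).

\begin{theorem}[Konyagin \cite{Ko}]\label{thm:konyagin}
Let $0<\eps<1$ and $k\geq16$, and suppose that
\begin{equation}\label{eq:range}
t\geq\frac{\log k}{(\log\log k)^{1-\eps}}.
\end{equation}
Then, for some $c(\eps)>0$,
\[
\max_{\xi\in\F_p^\times}\Bigl|\frac1t\sum_{u\in H}e^{2\pi i\xi u/p}\Bigr|\leq1-\frac{c(\eps)}{(\log k)^{1+\eps}},
\qquad\text{and}\qquad
\gamma(k,p)\ll_\eps(\log k)^{2+\eps}.
\]
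\end{theorem}

If $t$ is at most a power of $\log p$, the lower bound \eqref{eq:lower} is $(\log k)^{1-o(1)}$. Konyagin's work of 1992 thus leaves the following question.

\begin{problem}\label{problem}
Does \eqref{eq:range} imply $\gamma(k,p)\ll_\eps(\log k)^{1+\eps}$?
\end{problem}

When $t/\log p$ is large, a positive answer is predicted by the conjecture of Montgomery, Vaughan and Wooley on Gauss sums \cite{MVW}. Sum-product estimates \cite{BGK,CP} give bounds for $\gamma(k,p)$ that are exponential in $\log p/\log t$, and so improve on Theorem \ref{thm:konyagin} only for $t\geq p^{c/\log\log p}$. For smaller $t$, one can insert Konyagin's exponential sum estimate into the spectral bound for the diameter of a graph \cite{CFM}, which gives $\delta(k,p)\ll_\eps(\log k)^{3/2+\eps}$. We know of no smaller exponent. Our first result solves Problem \ref{problem}.

\begin{theoremA}\label{thm:A}
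Let $0<\eps<1$ and $k\geq16$. If \eqref{eq:range} holds, then $\gamma(k,p)\ll_\eps(\log k)^{1+\eps}$.
\end{theoremA}

This is a consequence of the following more precise statement, in which $\varphi$ is Euler's function.

\begin{theoremA}\label{thm:B}
\leavevmode
\begin{enumerate}
\item For all $t\geq2$, we have $\delta(k,p)\ll p^{2/\varphi(t)}\log p\,\log\log p$.
\item If $t\geq(\log p)^{1+\eps}$, then, for some $c(\eps)>0$,
\[
\max_{\xi\in\F_p^\times}\Bigl|\frac1t\sum_{u\in H}e^{2\pi i\xi u/p}\Bigr|\leq1-\frac{c(\eps)}{\log p},
\qquad\text{and}\qquad
\delta(k,p)\ll_\eps\log p.
\]
\end{enumerate}
The bounds for $\delta(k,p)$ hold for $\gamma(k,p)$ if $t$ is even, and with an additional factor $\log\log p$ if $t$ is odd.
\end{theoremA}

In case (2) the order of magnitude suggested by \cite{MVW} is $\log p/\log t$, and we do not prove this.

Konyagin's method also applies to the Markov chain
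\begin{equation}\label{eq:chain}
X_{j+1}=aX_j+B_j
\end{equation}
on $\F_p$, where $a\in\F_p^\times$ is fixed and the $B_j$ are independent with a common law $\nu$. For $a=2$ this is the process of Chung, Diaconis and Graham \cite{CDG}, whose mixing time for most moduli was found by Eberhard and Varj\'u \cite{EV}. Assuming the Riemann hypothesis for Dedekind zeta functions, Breuillard and Varj\'u \cite{BV2} proved a cut-off at time $\asymp\log p$ for most $p$ and most $a$. For \emph{all} $p$ and \emph{all} $a$ of large order, the best bound we are aware of is $(\log p)^{2+o(1)}$ \cite{Ko,BV2}. Here too the exponent can be lowered to $1$, which is optimal if the support of $\nu$ has bounded size.

\begin{theoremA}\label{thm:C}
Let $a\in\F_p^\times$ have order $t$, and suppose that $\nu$ gives mass at least $\theta>0$ to each of two points. Let $s\geq1$. For any starting point, the law of $X_j$ is within $2^{-s}$ of the uniform law in total variation as soon as
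\[
j\geq Cs\,\theta^{-2}p^{2/\varphi(t)}\log p\,(\log\log p)^5,
\]
where $C$ is an absolute constant.
\end{theoremA}

For a prescribed multiplier, there is a serious obstacle to removing the powers of $\log\log p$. Say that $a\in\F_p^\times$ is a \emph{$C$-base} if every element of $\F_p$ can be written as
\[
\sum_{0\leq i<\ell}c_ia^i,\qquad\text{with } c_i\in\Z \text{ and } \ell+\sum_i|c_i|\leq C\log p.
\]
If there were a $C$ such that, for almost all $p$, all elements of large order are $C$-bases, then Lehmer's conjecture would follow by the counting argument of Breuillard and Varj\'u \cite{BV1}. With two multipliers, no conjecture is needed.

\begin{theoremA}\label{thm:D}
For each $\eps>0$ there are a constant $C$ and a set of primes $\mathcal E$, having $O_\eps(X^\eps)$ elements up to $X$, with the following property. Let $p\notin\mathcal E$, and let $a,b\in\F_p^\times$ satisfy no relation $a^ib^j=1$ with $0<\max(|i|,|j|)\leq(\log p)^5$. Then one of $a$, $b$, $ab$ is a $C$-base.
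\end{theoremA}

In particular, by Horner's rule, every translation of $\F_p$ is then a word of length $O_\eps(\log p)$ in $x\mapsto ax$, $x\mapsto bx$, $x\mapsto x+1$ and their inverses.

\subsection{Some ideas of the proofs}
Our proof of Theorem \ref{thm:D} draws on the work of Fr\k{a}czyk and Pham \cite{FP} on short geodesics in arithmetic orbifolds, which has two steps. First, a height inequality, namely the theorem of Amoroso and David \cite{AD}, forces the eigenvalues of a short element to be multiplicatively dependent. Second, the Galois group is made to act on the resulting relations, and this leaves very few possibilities for them.

For Theorem \ref{thm:B} we carry out two analogous steps with additive relations. A height inequality for subspaces shows that all elements of $H$ depend linearly on a set $S\subset H$ of size at most $2\log p$. The relations span a rational subspace of $\Q[H]$ of codimension at most $\log p$. The action of $\Gal(\Q(\zeta_t)/\Q)$ shows that a few translates of this subspace span the whole factor $\Q(\zeta_t)$ of $\Q[H]$. It follows that the lattice of relations modulo $p$ among a few translates of $S$ has no quotient of large covolume. The reverse Minkowski theorem of Regev and Stephens-Davidowitz \cite{RS} then provides short representations. No lower bound for Mahler measures is needed here.

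For Theorem \ref{thm:C} we show that a slow multiplier is the reduction of an algebraic number of small Mahler measure. As in \cite{Ko}, Dobrowolski's theorem then applies. For Theorem \ref{thm:D} we use the two steps of \cite{FP} in their original multiplicative form.

\subsection{Notations}
We write $f\ll g$ if $f\leq Cg$, where $C$ is absolute unless a subscript says otherwise. The Euclidean norm is $|\cdot|$, and $\|x\|$ is the distance from $x\in\R/\Z$ to $0$. The Mahler measure is $\M$ and the absolute logarithmic Weil height is $h$, so that $\log\M(\alpha)=[\Q(\alpha):\Q]\,h(\alpha)$. The group of complex $t$-th roots of unity is $\mu_t=\langle\zeta_t\rangle$.

\section{Geometric and Diophantine Preliminaries}

This section recalls the results that we use, and introduces the lattices on which all the proofs are based.

\subsection{Lattices}
A \emph{lattice} $L$ is a discrete subgroup of a Euclidean space. Its covolume, dual and covering radius are taken in its real span, and $\covol(0)=1$. If $L'\subset L$ is primitive, the \emph{quotient} $L/L'$ is the projection of $L$ orthogonally to $L'$. It has covolume $\covol(L)/\covol(L')$. The duals of the quotients of $L$ are the primitive sublattices of $L^*$.

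A lattice is \emph{stable} if it has covolume $1$ and all its sublattices have covolume at least $1$. We need two facts due to Stuhler \cite{St} and Grayson \cite{Gr}. First, for sublattices $L_1,L_2\subset L$,
\begin{equation}\label{eq:stuhler}
\covol(L_1+L_2)\covol(L_1\cap L_2)\leq\covol(L_1)\covol(L_2).
\end{equation}
Second, $L$ has a \emph{canonical filtration} $0=L_0\subset\dots\subset L_r=L$ by primitive sublattices, where $L_i/L_{i-1}$ is a stable lattice dilated by a factor $\rho_i$, and $\rho_1<\dots<\rho_r$.

\begin{theorem}[Regev--Stephens-Davidowitz \cite{RS}, Klartag--Lehec \cite{KL}]\label{thm:RS}
Let $L$ be a lattice of rank $n$, and put $\tau_n=10(\log n+2)$.
\begin{enumerate}
\item If all sublattices of $L$ have covolume at least $1$, then $\sum_{y\in L\setminus\{0\}}e^{-\pi\tau_n^2|y|^2}\leq\frac12$.
\item If $L$ is stable, then its covering radius is $\ll\sqrt n$.
\end{enumerate}
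\end{theorem}

Part (2) is proved in \cite[\S6]{RS} with a factor equal to the largest isotropic constant in dimensions up to $n$. This factor is bounded, by the solution of the slicing problem \cite{KL}.

\subsection{Lattices of relations}\label{ss:relations}
Let $(x_i)_{i\in I}$ be a family in $\F_p^\times$. It will be either the group $H$, indexed by itself, or a progression $(a^i)_{i\geq0}$. Let $\Z^{(I)}\subset\Q^{(I)}$ denote the finitely supported vectors, with the standard Euclidean norm, and put
\[
\Lambda=\Bigl\{c\in\Z^{(I)}\ \Big|\ \sum_ic_ix_i=0\text{ in }\F_p\Bigr\}.
\]
If $S\subset I$ is finite and non-empty, the lattice $\Lambda_S=\Lambda\cap\Z^S$ has covolume $p$. For $\lambda>0$, we call $S$ \emph{$\lambda$-complete} if every quotient of $\Lambda_S$ has covolume at most $e^{\lambda r}$, where $r$ is the rank of the quotient.

\begin{lemma}\label{lem:complete}
Let $S$ be $\lambda$-complete, $n=|S|$, and $q_S(\xi)=\sum_{i\in S}\|\xi x_i/p\|^2$. Then:
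\begin{enumerate}
\item every element of $\F_p$ equals $\sum_{i\in S}c_ix_i$ for some $c\in\Z^S$ with $\sum_i|c_i|\ll e^\lambda n$;
\item $q_S(\xi)\geq e^{-2\lambda}$ for all $\xi\in\F_p^\times$;
\item $\sum_{\xi\in\F_p^\times}\exp\bigl(-\pi\tau_n^2e^{2\lambda}q_S(\xi)\bigr)\leq\frac12$.
\end{enumerate}
\end{lemma}

\begin{proof}
In the canonical filtration of $\Lambda_S$ we have $\rho_i\leq\rho_r\leq e^\lambda$. The square of the covering radius is subadditive along a filtration. By Theorem \ref{thm:RS}(2), the covering radius of $\Lambda_S$ is therefore $\ll e^\lambda\sqrt n$. So each class of $\Z^S/\Lambda_S\simeq\F_p$ contains a vector of length $\ll e^\lambda\sqrt n$, and (1) follows from the Cauchy--Schwarz inequality.

For $\xi\in\F_p^\times$, let $y_\xi\in(-\frac12,\frac12)^S$ have coordinates congruent to $\xi x_i/p$ modulo $1$. These are distinct non-zero vectors of $\Lambda_S^*$, and $|y_\xi|^2=q_S(\xi)$. All sublattices of $e^\lambda\Lambda_S^*$ have covolume at least $1$. Those of rank one give (2), and Theorem \ref{thm:RS}(1) gives (3).
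\end{proof}

\subsection{The Lehmer problem in dimensions one and two}
The following results are used only in Section \ref{sec:slow}.

\begin{theorem}\label{thm:heights}
There are absolute constants $c_1,c_2,\kappa,C_3>0$ such that, for every $d\geq1$:
\begin{enumerate}
\item \textup{(Dobrowolski \cite{Do})} If $\alpha\neq0$ has degree at most $d$ and is not a root of unity, then $\log\M(\alpha)\geq c_1(\log3d)^{-3}$.
\item \textup{(Amoroso--David \cite[Th\'eor\`eme 1.6]{AD})} If $\alpha$ and $\beta$ are multiplicatively independent and $[\Q(\alpha,\beta):\Q]\leq d$, then $h(\alpha)h(\beta)\geq c_2\,d^{-1}(\log3d)^{-\kappa}$.
\item \textup{(Dubickas--Konyagin \cite{DK})} There are at most $C_3^{\,d}$ algebraic integers of degree at most $d$ and Mahler measure at most $2$.
\end{enumerate}
\end{theorem}

\section{Linear dependence of power residues}

We keep the notation of \S\ref{ss:relations}. All subspaces in this section are finite-dimensional over $\Q$. Call a subspace $W\subset\Q^{(I)}$ \emph{admissible} if $W\cap\Z^{(I)}\subset\Lambda$. Thus $W$ is a system of linear relations all of whose integral consequences hold among the $x_i$.

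When $I=H$, we identify $\Q^H$ with the group algebra $\Q[H]$. Multiplication by an element of $H$ is then an isometry preserving $\Lambda$. The aim of this section is the following proposition, which is the first of the two steps towards Theorem \ref{thm:B}.

\begin{proposition}\label{prop:dependence}
Let $\lambda\geq1$. There are a non-empty set $S\subset H$ with $|S|\leq2\log p$, and subspaces $\mathcal R(T)\subset\Q[H]$ indexed by the subsets $T\subset H$, such that:
\begin{enumerate}
\item $\mathcal R(gT)=g\mathcal R(T)$ for $g\in H$, and $\mathcal R(T)\subset\mathcal R(T')$ for $T\subset T'$;
\item $\mathcal R(S)$ has codimension at most $(\log p)/\lambda$;
\item if $T\supset S$ is not $(\lambda+\frac12)$-complete, then $\mathcal R(T)$ is admissible.
\end{enumerate}
\end{proposition}

We first work with an arbitrary family $(x_i)_{i\in I}$. For a subspace $W$ and a finite set $S\subset I$, define
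\begin{gather*}
d(W)=\log\covol(W\cap\Lambda),\qquad f_\lambda(W)=d(W)-\lambda\dim W,\\
\psi_\lambda(S)=\lambda|S|+\min_{W\subset\Q^S}f_\lambda(W).
\end{gather*}
The squared covolume of a lattice of integer vectors is a positive integer. Hence $d(W)\geq0$, and the minimum is attained. By \eqref{eq:stuhler},
\begin{equation}\label{eq:submod}
f_\lambda(W+W')+f_\lambda(W\cap W')\leq f_\lambda(W)+f_\lambda(W').
\end{equation}
So the sum of two minimizers of $f_\lambda$ in $\Q^S$ is again a minimizer, and there is a largest one. We denote it by $W_\lambda(S)$.

\begin{lemma}\label{lem:psi}
Let $S,T\subset I$ be finite.
\begin{enumerate}
\item We have $d(W_\lambda(S))+\lambda\bigl(|S|-\dim W_\lambda(S)\bigr)=\psi_\lambda(S)\leq\log p$.
\item If $S\neq\emptyset$ is not $\lambda$-complete, then $W_\lambda(S)$ is admissible.
\item We have $\psi_\lambda(S\cup T)+\psi_\lambda(S\cap T)\leq\psi_\lambda(S)+\psi_\lambda(T)$.
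\item If $S\subset T$, then $W_\lambda(S)\subset W_\lambda(T)$.
\item If $W\subset\Q^T$ and $\lambda|T|+f_\lambda(W)\leq\psi_\lambda(T)+\eta$ with $\eta>0$, then $W\subset W_{\lambda+\eta}(T)$.
\end{enumerate}
\end{lemma}

\begin{proof}
We have $\psi_\lambda(\emptyset)=0$, and $d(\Q^S)=\log p$ for $S\neq\emptyset$. This gives (1).

The quotient of $\Lambda_S$ by $W\cap\Lambda$ has rank $|S|-\dim W$ and covolume $pe^{-d(W)}$. So if $S$ is not $\lambda$-complete, then $d(W_\lambda(S))\leq\psi_\lambda(S)<\log p$. On the other hand, if $W\subset\Q^S$ is not admissible, then $W\cap\Lambda$ has index $p$ in $W\cap\Z^S$, whence $d(W)\geq\log p$. This proves (2).

For (3), apply \eqref{eq:submod} to $W_\lambda(S)$ and $W_\lambda(T)$.

If $W\subset\Q^T$ is not contained in $W_\lambda(T)$, then $W+W_\lambda(T)$ is not a minimizer. So \eqref{eq:submod} gives
\begin{equation}\label{eq:strict}
f_\lambda(W)>f_\lambda\bigl(W\cap W_\lambda(T)\bigr).
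\end{equation}
This cannot happen for $W=W_\lambda(S)$ with $S\subset T$, which proves (4).

Finally, let $W$ be as in (5), and suppose that $W_1=W\cap W_{\lambda+\eta}(T)$ differs from $W$. By \eqref{eq:strict} with $\lambda+\eta$ in place of $\lambda$,
\[
f_\lambda(W)>f_\lambda(W_1)+\eta(\dim W-\dim W_1)\geq\psi_\lambda(T)-\lambda|T|+\eta.
\]
This contradicts the hypothesis.
\end{proof}

The next lemma says that an element which adds little to $\psi_\lambda$ depends linearly on the previous ones.

\begin{lemma}\label{lem:relation}
Let $\lambda\geq1$ and $i\notin T$, and suppose that $\psi_\lambda(T\cup\{i\})\leq\psi_\lambda(T)+\frac12$. Then $W_\lambda(T\cup\{i\})$ contains a vector $r_i\in\Lambda$ whose $i$-th coordinate is $1$, and
\[
W_\lambda(T\cup\{i\})\subset W_{\lambda+1/2}(T)\oplus\Q r_i.
\]
\end{lemma}

\begin{proof}
Put $W=W_\lambda(T\cup\{i\})$ and $W'=W\cap\Q^T$. If $W=W'$, then $\psi_\lambda(T\cup\{i\})\geq\psi_\lambda(T)+\lambda$, which is excluded. So $\dim W=\dim W'+1$, and the $i$-th coordinates of the vectors of $W\cap\Lambda$ form a group $m\Z$ with $m\geq1$.

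Choose $r_i\in W\cap\Lambda$ with $i$-th coordinate $m$. Then $W\cap\Lambda=(W'\cap\Lambda)\oplus\Z r_i$, and $r_i$ is at distance at least $m$ from $\R^T$. Hence $d(W)\geq d(W')+\log m$, and
\[
\psi_\lambda(T)+\tfrac12\geq\psi_\lambda(T\cup\{i\})\geq\lambda|T|+f_\lambda(W')+\log m\geq\psi_\lambda(T)+\log m.
\]
As $\log2>\frac12$, we get $m=1$. The same chain of inequalities and Lemma \ref{lem:psi}(5) give $W'\subset W_{\lambda+1/2}(T)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:dependence}]
Define
\[
\mathcal R(T)=W_{\lambda+1/2}(T)+\sum_{u\in H}W_\lambda(T\cup\{u\}).
\]
Property (1) follows from the invariance of $f_\lambda$ under $H$ and from Lemma \ref{lem:psi}(4).

Choose $S\subset H$ to maximize $\psi_\lambda(S)-|S|/2$. On a singleton, $\psi_\lambda$ equals $\min(\lambda,\log p)>\frac12$, so the maximum is positive. Hence $S\neq\emptyset$ and $|S|\leq2\psi_\lambda(S)\leq2\log p$.

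Let $T\supset S$ and $u\in H\setminus T$. By Lemma \ref{lem:psi}(3) and the choice of $S$,
\[
\psi_\lambda(T\cup\{u\})-\psi_\lambda(T)\leq\psi_\lambda(S\cup\{u\})-\psi_\lambda(S)\leq\tfrac12.
\]
So Lemma \ref{lem:relation} provides a vector $r_u\in\Lambda$ supported on $T\cup\{u\}$. Moreover $W_\lambda(T)\subset W_{\lambda+1/2}(T)$, by Lemma \ref{lem:psi}(5). Therefore
\[
\mathcal R(T)=W_{\lambda+1/2}(T)\oplus\bigoplus_{u\in H\setminus T}\Q r_u.
\]
The codimension of this space is $|T|-\dim W_{\lambda+1/2}(T)$, so (2) follows from Lemma \ref{lem:psi}(1).

Suppose that $T$ is not $(\lambda+\frac12)$-complete, and let $c\in\mathcal R(T)\cap\Z^H$. Then $c-\sum_{u\notin T}c_ur_u$ is an integer vector of $W_{\lambda+1/2}(T)$. It lies in $\Lambda$ by Lemma \ref{lem:psi}(2). Thus $c\in\Lambda$, which proves (3).
\end{proof}

\section{Constructing complete sets from the Galois action}

We now prove Theorems \ref{thm:A} and \ref{thm:B}. By Proposition \ref{prop:dependence}, it is enough to find a few translates of $\mathcal R(S)$ whose sum is not admissible. Over $\C$, a subspace of small codimension in the group algebra can be invariant under $H$ and miss any prescribed character. The point is that $\mathcal R(S)$ is defined over $\Q$, so it cannot distinguish between conjugate characters.

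\subsection{Translates of a rational subspace}
Let $F=\Q(\zeta_t)\subset\C$, $G=\Gal(F/\Q)$ and $N=|G|=\varphi(t)$. The rescaling of coordinates in the next proof is that of Barthe \cite{Ba} and Forster \cite{Fo}.

\begin{lemma}\label{lem:galois}
For any two $\Q$-subspaces $A,B\subset F$, there is $\zeta\in\mu_t$ such that
\[
\codim(A+\zeta B)\leq\frac{\codim A\cdot\codim B}{N}.
\]
\end{lemma}

\begin{proof}
Let $U$ and $V$ be the orthogonal complements of $A$ and $B$ for the trace form. The complement of $A+\zeta B$ is $U\cap\zeta^{-1}V$, so it suffices to prove that
\begin{equation}\label{eq:average}
\frac1t\sum_{\zeta\in\mu_t}\dim(U\cap\zeta V)\leq\frac{\dim U\cdot\dim V}{N}.
\end{equation}
We may assume that $r=\dim U\geq1$. Identify $F\otimes_\Q\C$ with $\C^G$ by $y\mapsto(\sigma y)_{\sigma\in G}$. Then $\zeta\in\mu_t$ acts as the unitary matrix $\diag(\sigma\zeta)$.

For $s\in\R^G$ put $D_s=\diag(e^{s_\sigma/2})$. Let $P$ and $Q$ be the orthogonal projections onto $D_s(U\otimes\C)$ and $D_s(V\otimes\C)$. Since $D_s$ commutes with $\zeta$, the images of $P$ and $\zeta Q\zeta^{-1}$ meet in a space of dimension $\dim(U\cap\zeta V)$. Hence
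\[
\dim(U\cap\zeta V)\leq\tr(P\zeta Q\zeta^{-1}).
\]
Distinct elements of $G$ restrict to distinct characters of $\mu_t$. So the average of $\zeta Q\zeta^{-1}$ is the diagonal part of $Q$, and
\begin{equation}\label{eq:diagonal}
\frac1t\sum_{\zeta\in\mu_t}\dim(U\cap\zeta V)\leq\sum_{\sigma\in G}P_{\sigma\sigma}Q_{\sigma\sigma}\leq\dim V\cdot\max_\sigma P_{\sigma\sigma}.
\end{equation}

It remains to choose $s$. Let $y_1,\dots,y_r$ be a basis of $U$, and let $Y$ be the $N\times r$ matrix $(\sigma y_j)$. For $\Sigma\subset G$ with $|\Sigma|=r$, let $\Delta_\Sigma\in F$ be the corresponding minor of $Y$. Consider
\[
\Theta(s)=\log\det(Y^*D_s^2Y)-\frac rN\sum_{\sigma\in G}s_\sigma.
\]
As $P=D_sY(Y^*D_s^2Y)^{-1}Y^*D_s$, we have $\partial\Theta/\partial s_\sigma=P_{\sigma\sigma}-r/N$. By the Cauchy--Binet formula,
\[
\det(Y^*D_s^2Y)=\sum_{|\Sigma|=r}|\Delta_\Sigma|^2\exp\Bigl(\sum_{\sigma\in\Sigma}s_\sigma\Bigr).
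\]
Fix $\Sigma$ with $\Delta_\Sigma\neq0$. For every $\omega\in G$ we have $\Delta_{\omega\Sigma}=\pm\omega(\Delta_\Sigma)\neq0$. The average of $\sum_{\sigma\in\omega\Sigma}s_\sigma$ over $\omega\in G$ is $\frac rN\sum_{\sigma\in G}s_\sigma$. Keeping a term for which this sum is at least its average, we find
\[
\Theta(s)\geq\min_{\omega\in G}\log|\omega(\Delta_\Sigma)|^2\qquad\text{for all } s.
\]
Thus, for any $\eta>0$, the function $\Theta(s)+\eta(1+|s|^2)^{1/2}$ attains a minimum. At such a point $|\nabla\Theta|\leq\eta$, so $P_{\sigma\sigma}\leq r/N+\eta$ for all $\sigma$. Inserting this in \eqref{eq:diagonal} and letting $\eta\to0$ gives \eqref{eq:average}.
\end{proof}

\begin{proposition}\label{prop:main}
Let $\lambda\geq1$, and let $J\geq1$ be an integer such that
\begin{equation}\label{eq:J}
\frac{\log p}{\lambda}\Bigl(\frac{\log p}{\lambda\varphi(t)}\Bigr)^{J-1}<1.
\end{equation}
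Then $H$ has a $(\lambda+\frac12)$-complete subset $T$ with $|T|\leq2J\log p$.
\end{proposition}

\begin{proof}
A generator $g$ of $H$ identifies $\Z[H]$ with $\Z[z]/(z^t-1)$, and $\Lambda$ with the kernel of evaluation at $g\in\F_p$. Let $\Phi_t$ be the $t$-th cyclotomic polynomial and $\Psi=(z^t-1)/\Phi_t$. In $\F_p$, the element $g$ is a root of $\Phi_t$ and a simple root of $z^t-1$. So $\Psi\notin\Lambda$, and no admissible subspace contains the ideal $E=\Psi\cdot\Q[H]$.

As a $\Q[H]$-module, $E$ is isomorphic to $F$, with $g$ acting as $\zeta_t$. Take $S$ and $\mathcal R$ from Proposition \ref{prop:dependence}, and put $A=\mathcal R(S)\cap E$. Its codimension in $E$ is at most $(\log p)/\lambda$. Applying Lemma \ref{lem:galois} $J-1$ times, we find $g_1=1,g_2,\dots,g_J\in H$ such that the codimension of $g_1A+\dots+g_JA$ in $E$ is at most the left side of \eqref{eq:J}. This codimension is therefore $0$.

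Let $T=g_1S\cup\dots\cup g_JS$. By Proposition \ref{prop:dependence}(1), $\mathcal R(T)\supset\sum_jg_j\mathcal R(S)\supset E$. So $\mathcal R(T)$ is not admissible. Since $T\supset S$, Proposition \ref{prop:dependence}(3) shows that $T$ is $(\lambda+\frac12)$-complete.
\end{proof}

To remove the signs we use a known inequality (compare \cite{CCP}), whose short proof we include.

\begin{lemma}\label{lem:signs}
We have $\gamma(k,p)\ll\delta(k,p)\log\log p$.
\end{lemma}

\begin{proof}
Let $A_j$ be the set of sums of at most $j\delta(k,p)$ elements of $H$. Then $A_1-A_1=\F_p$. Ruzsa's triangle inequality \cite[Ch.~2]{TV} gives $|A_j|\,|A_1-A_1|\leq|A_j+A_1|^2$, that is,
\[
p/|A_{j+1}|\leq(p/|A_j|)^{1/2}.
\]
Hence $p/|A_j|\leq p^{2^{-j}}$. Once $2^j>\log_2p$, we have $|A_j|>p/2$, and so $A_{2j}=\F_p$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:B}]
For (1), take $\lambda=1+2(\log p)/\varphi(t)$ and $J=2+\lfloor\log_2\log p\rfloor$. The left side of \eqref{eq:J} is at most $2^{1-J}\log p<1$. Proposition \ref{prop:main} and Lemma \ref{lem:complete}(1) give
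\[
\delta(k,p)\ll e^\lambda J\log p\ll p^{2/\varphi(t)}\log p\,\log\log p.
\]

For (2), we may assume that $p$ is large in terms of $\eps$, so that $\varphi(t)\geq(\log p)^{1+\eps/2}$. Then \eqref{eq:J} holds with $\lambda=1$ and $J=2+\lfloor2/\eps\rfloor$. We obtain a $\frac32$-complete set $T\subset H$ with $|T|\ll_\eps\log p$, and Lemma \ref{lem:complete}(1) gives the bound for $\delta(k,p)$.

Averaging Lemma \ref{lem:complete}(2) over a coset of $H$, we get
\[
\frac1t\sum_{u\in H}\|\xi u/p\|^2=\frac1{t|T|}\sum_{u\in H}q_T(\xi u)\geq\frac{e^{-3}}{|T|}\qquad(\xi\in\F_p^\times).
\]
Since $1-\cos2\pi x\geq8\|x\|^2$, it follows that
\[
1-\Bigl|\frac1t\sum_{u\in H}e^{2\pi i\xi u/p}\Bigr|^2
\geq\frac8{t^2}\sum_{g\in H\setminus\{1\}}\sum_{u\in H}\|\xi(1-g)u/p\|^2
\geq\frac{4e^{-3}}{|T|}.
\]
This gives the bound for the exponential sum.

Finally, $-1\in H$ if $t$ is even, and Lemma \ref{lem:signs} applies if $t$ is odd.
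\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:A}]
If $k\leq p^{1/4}$, the classical bound $(k-1)\sqrt p$ for Gauss sums gives $\gamma(k,p)\leq4$. Otherwise $\log k\asymp\log p$, and we may assume that $p$ is large in terms of $\eps$. From \eqref{eq:range} and $\varphi(t)\gg t/\log\log t$ we get
\[
\frac{\log p}{\varphi(t)}\ll(\log\log p)^{1-\eps}\log\log\log p.
\]
Thus $p^{2/\varphi(t)}\ll_\eps(\log p)^{\eps/2}$. By Theorem \ref{thm:B},
\[
\gamma(k,p)\ll_\eps(\log p)^{1+\eps/2}(\log\log p)^2\ll_\eps(\log k)^{1+\eps}.\qedhere
\]
\end{proof}

\section{Structure of Slow Multipliers}\label{sec:slow}

It remains to prove Theorems \ref{thm:C} and \ref{thm:D}. We now apply \S\ref{ss:relations} to the family $(a^i)_{i\geq0}$, where $a\in\F_p^\times$. Thus $\Z^{(I)}=\Z[z]$, and $\Lambda$ consists of the polynomials vanishing at $a$. We say that $(a,\ell)$ is \emph{$\lambda$-complete} if $\{0,\dots,\ell-1\}$ is.

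\begin{proposition}\label{prop:lift}
Let $\lambda\geq1$ and $\ell\geq4\log p$. If $(a,\ell)$ is not $\lambda$-complete, there is a non-constant irreducible polynomial $A\in\Z[z]$ with
\[
A(a)=0\text{ in }\F_p,\qquad\deg A\leq\frac{\log p}{\lambda},\qquad\log\M(A)\leq\frac{4\log p}{\ell}.
\]
\end{proposition}

\begin{proof}
We start with a standard fact. Let $W\subset\Q[z]$ be a subspace of dimension $r\geq1$. Comparing degrees shows that $\dim(W+zW)\geq r+1$. We claim that if equality holds, then $W$ has a basis $B,zB,\dots,z^{r-1}B$. This is clear for $r=1$. For $r>1$, the space $W'=\{P\in W\mid zP\in W\}$ has dimension $r-1$. Since $W'+zW'\subset W$ has dimension at least $r$, it equals $W$, and the claim follows by induction.

Put $W_j=W_\lambda(\{0,\dots,j-1\})$ and $n_j=j-\dim W_j$. By Lemma \ref{lem:psi}(1),
\[
0\leq n_j\leq(\log p)/\lambda\qquad\text{and}\qquad d(W_j)\leq\log p.
\]
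Multiplication by $z$ preserves $f_\lambda$, so Lemma \ref{lem:psi}(4) gives $W_j+zW_j\subset W_{j+1}$. For $j\geq\ell/2$ we have $W_j\neq0$, and therefore $n_{j+1}\leq n_j$.

There are $\lfloor\ell/2\rfloor>\log p$ integers $j$ with $\ell/2\leq j<\ell$, so $n_{j+1}=n_j$ for one of them. By the claim, $W_j$ then has a basis $B,zB,\dots,z^{r-1}B$, with
\[
r=j-n_j\geq\ell/4\qquad\text{and}\qquad\deg B\leq n_j.
\]
We take $B\in\Z[z]$ primitive. The space $W_\ell$ is admissible by Lemma \ref{lem:psi}(2), and hence so is its subspace $W_j$. Thus $B(a)=0$ in $\F_p$. By Gauss's lemma, $B,zB,\dots,z^{r-1}B$ is a basis of $W_j\cap\Z[z]=W_j\cap\Lambda$.

Each Gram--Schmidt vector of this basis is $B$ times a monic real polynomial. By Landau's inequality, its norm is at least its Mahler measure, and so at least $\M(B)$. Therefore
\[
r\log\M(B)\leq d(W_j)\leq\log p.
\]
Any irreducible factor $A$ of $B$ vanishing at $a$ has the required properties.
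\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:C}]
Let $\lambda=1+(\log p)/\varphi(t)$ and $\ell=\lceil C_0\log p\,(\log\log p)^3\rceil$, with $C_0$ a large absolute constant. We first show that $(a,\ell)$ is $\lambda$-complete.

If not, let $A$ be given by Proposition \ref{prop:lift}. Then $A\neq\pm z$ and $\deg A<\varphi(t)\leq p-1$. Suppose that $A=\pm\Phi_m$. Since $\varphi(m)<p-1$, we have $p\nmid m$, so $a$ has order $m$. This contradicts $\varphi(m)<\varphi(t)$. Hence Theorem \ref{thm:heights}(1) gives $\log\M(A)\gg(\log\log p)^{-3}$, which is incompatible with Proposition \ref{prop:lift} if $C_0$ is large.

Let $b\neq b'$ be points of mass at least $\theta$. The Fourier transform of $\nu$ satisfies
\[
|\hat\nu(\xi)|^2\leq1-2\theta^2\bigl(1-\cos(2\pi\xi(b-b')/p)\bigr)\leq\exp\bigl(-16\theta^2\|\xi(b-b')/p\|^2\bigr).
\]
Put $q(\xi)=\sum_{0\leq i<\ell}\|\xi a^i/p\|^2$, let $K\geq1$ be an integer, and let $j\geq K\ell$. Write $\Delta$ for the total variation distance in the theorem. By \eqref{eq:chain}, the Cauchy--Schwarz inequality and Parseval's identity,
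\[
4\Delta^2\leq\sum_{\xi\neq0}\prod_{i=0}^{j-1}|\hat\nu(\xi a^i)|^2
\leq\sum_{\xi\neq0}\prod_{m=0}^{K-1}e^{-16\theta^2q(\xi a^{m\ell})}
\leq\sum_{\xi\neq0}e^{-16\theta^2Kq(\xi)}.
\]
In the second step we replaced $\xi(b-b')$ by $\xi$, and the third is H\"older's inequality.

Take the least $K$ with $16\theta^2K\geq2s\pi\tau_\ell^2e^{2\lambda}$. By Lemma \ref{lem:complete}(3), the last sum is at most $2^{-2s}$. Finally,
\[
K\ell\ll s\theta^{-2}p^{2/\varphi(t)}\log p\,(\log\log p)^5.\qedhere
\]
\end{proof}

For Theorem \ref{thm:D} we replace Dobrowolski's bound by the following one. In \cite{FP}, the Amoroso--David theorem is applied to two numbers whose degrees are comparable to their joint degree. We have no such information, and we make up for it by letting the Galois group act on the relation between $\alpha$, $\beta$ and $\alpha\beta$.

\begin{proposition}\label{prop:three}
There is an absolute constant $\eta_0>0$ such that, for any multiplicatively independent algebraic numbers $\alpha$ and $\beta$,
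\[
\max\bigl\{\log\M(\alpha),\ \log\M(\beta),\ \log\M(\alpha\beta)\bigr\}\geq\eta_0.
\]
\end{proposition}

\begin{proof}
Let $\eta$ be the maximum; we may assume that $\eta\leq1$. Write $(\alpha_1,\alpha_2,\alpha_3)=(\alpha,\beta,\alpha\beta)$. The quotient of $\overline\Q^\times$ by the roots of unity is a $\Q$-vector space with an action of $\Gal(\overline\Q/\Q)$. Let $v_i$ be the class of $\alpha_i$, so that $v_1+v_2=v_3$.

Let $O_i$ be the orbit of $v_i$, and let $F_i\subset\Q(\alpha_i)$ be the fixed field of its stabilizer. Put $d_i=|O_i|=[F_i:\Q]$. Any two of the $v_i$ determine the third. So the three fields $F_iF_j$ with $i\neq j$ coincide, and their degree $D$ is the size of the orbit of $(v_1,v_2)$.

The norm $w_i$ of $\alpha_i$ from $\Q(\alpha_i)$ to $F_i$ has class $[\Q(\alpha_i):F_i]\,v_i$. Hence the $w_i$ are pairwise multiplicatively independent, and $h(w_i)=\log\M(\alpha_i)/d_i\leq\eta/d_i$. Theorem \ref{thm:heights}(2) gives the second inequality in
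\begin{equation}\label{eq:K}
D\leq d_id_j\leq KD\quad(i\neq j),\qquad\text{where } K=c_2^{-1}\eta^2(\log3D)^\kappa.
\end{equation}
In particular $K\geq1$. So it suffices to bound $D$ by an absolute constant.

By \eqref{eq:K}, all ratios $d_i/d_j$ are at most $K$, and $d_1^2\geq D/K$. At least $D\geq d_1d_2/K$ pairs in $O_1\times O_2$ have their sum in $O_3$, and $|O_3|\leq K(d_1d_2)^{1/2}$. The Balog--Szemer\'edi--Gowers theorem and the Ruzsa sumset inequalities \cite[Ch.~2]{TV} then give a subset $O\subset O_1$ with
\[
|O|\gg K^{-C}d_1\qquad\text{and}\qquad|O+O|\ll K^C|O|,
\]
where $C$ is absolute.

The Galois group acts on the span of $O_1$ through a finite quotient, and so preserves a positive definite quadratic form there. Thus $O$ lies on a sphere, and contains no non-trivial three-term arithmetic progression. Let $r_3(n)$ be the largest size of such a subset of $\{1,\dots,n\}$. Since $O$ is Freiman isomorphic to a set of integers, a theorem of Ruzsa \cite{Ru} gives
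\[
|O+O|\gg|O|\bigl(|O|/r_3(|O|)\bigr)^{1/4}.
\]
By Kelley and Meka \cite{KM}, $r_3(n)\ll n\exp(-c(\log n)^c)$ for an absolute $c>0$.

Now $K\ll(\log3D)^\kappa$, so $\log|O|\gg\log D$ when $D$ is large. Comparing the two bounds for $|O+O|$ then gives $(\log D)^c\ll\log\log D$. Hence $D$ is bounded.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:D}]
Fix $\lambda\geq1$ with $3\log C_3<\eps\lambda$. Call $p$ \emph{exceptional} if there are algebraic integers $\alpha_1,\alpha_2,\alpha_3$, of degree at most $(\log p)/\lambda$ and Mahler measure at most $2$, such that $\alpha_1\alpha_2-\alpha_3$ is non-zero and its norm is divisible by $p$.

We count the exceptional primes $p\leq X$. Put $d=(\log X)/\lambda$. By Theorem \ref{thm:heights}(3), at most $C_3^{3d}$ triples occur. For each of them, the norm of $\alpha_1\alpha_2-\alpha_3$ has absolute value at most $6^{d^3}$, and so has at most $3d^3$ prime factors. The count is therefore $O_\eps(X^\eps)$. Let $\mathcal E$ consist of the exceptional primes and all primes below a sufficiently large constant.

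Let $p\notin\mathcal E$, and fix a prime $\mathfrak P$ above $p$ in the ring of all algebraic integers. Put $\eta=\frac12\min(\eta_0,1)$ and $\ell=\lceil4(\log p)/\eta\rceil$. If one of $(a,\ell)$, $(b,\ell)$, $(ab,\ell)$ is $\lambda$-complete, Lemma \ref{lem:complete}(1) gives the conclusion.

Suppose that none of them is. The three polynomials given by Proposition \ref{prop:lift} have Mahler measure at most $e^\eta<2$, so they are monic up to sign. They have roots $\alpha_1,\alpha_2,\alpha_3$ reducing to $a,b,ab$ modulo $\mathfrak P$. As $p$ is not exceptional, $\alpha_1\alpha_2=\alpha_3$. By Proposition \ref{prop:three}, $\alpha_1$ and $\alpha_2$ are multiplicatively dependent.

It remains to bound the exponents in a relation. The field $\Q(\alpha_1,\alpha_2)$ has degree at most $(\log p)^2$. The number $w$ of its roots of unity satisfies $\varphi(w)\leq(\log p)^2$, so $w\leq(\log p)^{5/2}$. If $\alpha_1$ is a root of unity, then $a^w=1$, contrary to the hypothesis.

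Otherwise, $\alpha_1$ and $\alpha_2$ generate an infinite cyclic group modulo roots of unity. Let $\beta\in\Q(\alpha_1,\alpha_2)$ represent a generator, and write $\alpha_1=\zeta\beta^m$ and $\alpha_2=\zeta'\beta^n$, with $\zeta^w=\zeta'^w=1$ and $m\neq0$. Since $h(\alpha_i)\leq1$, Theorem \ref{thm:heights}(1) gives
\[
|m|,|n|\leq1/h(\beta)\leq(\log p)^{5/2}.
\]
Reducing $\alpha_1^{nw}\alpha_2^{-mw}=1$ modulo $\mathfrak P$ again contradicts the hypothesis.
\end{proof}

\begin{remark}
For $p\notin\mathcal E$, the same argument gives $\delta(k,p)\ll_\eps\log p$ in the wider range $\varphi(t)>\log p$. Indeed, suppose that no pair $(u,\ell)$ with $u\in H$ is $\lambda$-complete. Then each $u\in H$ has a lift $\alpha_u$ as above, and $\alpha_u\alpha_{u'}=\alpha_{uu'}$ for all $u,u'\in H$. So a generator of $H$ lifts to a primitive $t$-th root of unity of degree at most $\log p$, which is impossible.
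\end{remark}

\end{document}
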